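\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{thmZ}{Theorem Z}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\GG}{\mathbf G}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\binom{2n}{n}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Divisibility of $\binom{2n}{n}$ by products of consecutive integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an integer polynomial that splits into linear factors. We prove that $R(n)$ divides $\bn$ on a set of positive lower logarithmic density. In particular, $(2n)!/(n+k)!^2$ is an integer infinitely often for every $k$. This settles a problem of Erd\H os, Graham, Ruzsa and Straus, and two related problems from the book of Erd\H os and Graham also follow. The proof combines Kummer's criterion with an asymptotic formula for strings of smooth numbers of any length. We derive that formula from higher order Fourier analysis and the recently obtained zero-free half-plane for Dirichlet $L$-functions.
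\end{abstract}

\maketitle

\section{Introduction}

The ratio $(2n)!/(n!\,(n+1)!)$ is always an integer, and Balakran \cite{Bal} showed in 1929 that $(2n)!/(n+1)!^2$ is an integer infinitely often. Erd\H os, Graham, Ruzsa and Straus \cite{EGRS} asked whether the same is true of $(2n)!/(n+k)!^2$ for every $k$. Equivalently, does $((n+1)\cdots(n+k))^2$ divide $\bn$ infinitely often? Erd\H os and Graham \cite{EG} asked whether, for every $k$, the product $n(n-1)\cdots(n-k)$ divides $\bn$ even once.

Pomerance \cite{Pom,Pom2} proved that $(n+1)\cdots(n+k)$ divides $\bn$ for almost all $n$, and that each single factor $n-k$ does so infinitely often. Ford and Konyagin \cite{FK} proved that the $n$ with $n^\ell\mid\bn$ have a positive density $c_\ell$. In their problem the large prime factors of only one integer have to be controlled. We treat any number of factors, with any multiplicities.

\begin{thm}\label{main}
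Let $R\in\ZZ[t]$ be a nonzero polynomial that splits into linear factors over $\QQ$. Then the set of $n$ for which $R(n)$ divides $\bn$ has positive lower logarithmic density.
\end{thm}

\begin{cor}\label{erdos}
Let $k\ge1$.
\begin{enumerate}
\item[(a)] There are infinitely many $n$ with $(n+k)!^2\mid(2n)!$.
\item[(b)] There are infinitely many $n$ with $n(n-1)\cdots(n-k)\mid\bn$.
\item[(c)] There are infinitely many $m$ such that $k(k+1)\cdots(k+m-1)$ divides $(k+m)\cdots(k+2m-1)$.
\end{enumerate}
In each case the solutions have positive lower logarithmic density.
\end{cor}

Parts (a) and (b) are immediate. Part (c) answers a question of Erd\H os and Straus (see \cite{EG}). To deduce it, put $n=m+k-1$. The quotient of the two products is $(2n-k+1)!\,(k-1)!/n!^2$, which is an integer whenever $2n(2n-1)\cdots(2n-k+2)$ divides $\bn$. The three statements are Problems 727, 396 and 389 in \cite{Bloom}.

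Write $P^+(n)$ for the largest prime factor of $n$. Each part of Corollary \ref{erdos} requires a long string of consecutive integers with $P^+\ll\sqrt n$. Balog and Wooley \cite{BW} constructed such strings, but their examples are very sparse and give no information about the carries that govern $\bn$. For two consecutive integers, the joint Dickman law was proved by Ter\"av\"ainen \cite{Ter} in logarithmic density, and recently in \cite{OAD} in natural density. For three or more, positive density of strings with $P^+\le n^{1/u}$ has been known only for $u$ close to $1$; see \cite{Hil,TT2}. We need the following theorem, in which $\rho$ is Dickman's function.

\begin{thm}\label{smooth}
Let $a_jn+b_j$ $(1\le j\le k)$ be pairwise non-proportional linear forms with integer coefficients and $a_j\ge1$, and let $u_1,\dots,u_k\ge1$. The set of $n$ with $P^+(a_jn+b_j)\le n^{1/u_j}$ for all $j$ has logarithmic density $\rho(u_1)\cdots\rho(u_k)$.
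\end{thm}

Both theorems depend on the following recent result, at present available as a preprint. It is used only to obtain \eqref{qrh} below.

\begin{thmZ}[\cite{QRH}]
No Dirichlet $L$-function vanishes in the half-plane $\Re s>7/8$.
\end{thmZ}

See \cite{QRH2} for a second proof with $11/12$, and \cite{Liu} for a refinement. Any fixed half-plane $\Re s>\theta$ with $\theta<1$ would serve here, after a change of numerical exponents.

\subsection{Heuristics}
By Kummer's criterion, the exponent of $p$ in $\bn$ is the number of $i\ge1$ with $\{n/p^i\}\ge\frac12$. Suppose that all factors of $R(n)$ are $n^{1/u}$-smooth. A prime dividing one of them then has at least about $u$ chances to produce a carry, so divisibility should fail with probability roughly $2^{-u}$. This is much larger than the probability $\rho(u)^k$ of smoothness. We must therefore show that the digits remain random \emph{after conditioning} on smoothness. That turns out to follow from Theorem \ref{smooth}, applied to a larger system of forms. Full independence of the digits would give the densities $c_1^k$ and $c_1^{k+1}$ in parts (a) and (b) of Corollary \ref{erdos}. We do not prove these values.

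Tao's entropy decrement argument \cite{Tao,TaoEq,TT1} reduces Theorem \ref{smooth} to the Gowers uniformity of smooth numbers in almost all intervals of length $(\log X)^\eta$; compare \cite[Proposition 1.7]{MRTTZ}. For multiplicative functions, such uniformity was proved for length $X^\eta$ by Matom\"aki, Radziwi\l\l, Tao, Ter\"av\"ainen and Ziegler \cite{MRTTZ}. Shorter intervals are available for linear phases \cite{W1,Pil}, and there Walsh \cite{W2} reached $(\log X)^{\psi(X)}$, with $\psi(X)\to\infty$, under GRH. We take several ideas from these papers and from \cite{MRT2,MRSTT}: comparing nilsequences on intervals whose positions differ by a ratio of primes, gluing them by the Chinese remainder theorem, and using expansion and closed walks in the resulting graph.

Two further steps bring us down to $(\log X)^\eta$. First, a Hilbert space argument shows that a correlation with nilsequences survives repeated convolution with small primes. Each convolution lengthens the intervals, until they exceed any given power of $\log X$. Second, on these longer intervals we show that nilsequences which correlate after dilation extend to functions on $\RR_+\times\Zh$. There dilation is diagonalized by the characters $\chi(n)n^{i\tau}$, and Theorem Z gives cancellation.

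Section \ref{sec:small} disposes of the small prime factors of $R(n)$. Section \ref{sec:nil} collects facts on nilsequences, and Sections \ref{sec:long} and \ref{sec:dil} carry out the two steps just described. Theorem \ref{smooth} is proved in Section \ref{sec:thm2} and Theorem \ref{main} in Section \ref{sec:thm1}.

\section{Small prime factors}\label{sec:small}

Throughout, $X\to\infty$, $L=\log X$ and $e(t)=e^{2\pi it}$. The letters $p,q,\ell$ now denote primes. The symbol $\E$, and the word probability, refer to a random integer $n\in(X,Xe^{\sqrt L}]$ chosen with weight proportional to $1/n$. This $n$ is uniform to any modulus up to $\sqrt X$, within a factor $1+O(X^{-1/2})$. A shift by $O(L)$ changes its law by $O(L/X)$ in total variation. For bounded $f$ and $d\le L$,
\begin{equation}\label{dilate}
\E f(n)=\E\,d\one_{d\mid n}f(n/d)+o(1).
\end{equation}
These ranges of $n$ tile the large integers, so bounds for $\E$ give bounds for logarithmic densities.

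\begin{prop}\label{small}
Let $R$ be as in Theorem \ref{main}, and let $\delta>0$ be small and fixed. The probability that $v_p(R(n))>v_p\bn$ for some $p\le X^\delta$ is $O_R(\delta)+o(1)$.
\end{prop}

\begin{proof}
Let $J=\lfloor L/(2\log p)\rfloor$, so that $X^{1/4}\le p^J\le X^{1/2}$. The probability that $v_p(R(n))>J/10$ is $O(X^{-c})$ for some $c=c(R)>0$. The sum of this over $p\le X^\delta$ is $o(1)$.

Otherwise, failure at $p$ requires that $p\mid R(n)$, and that fewer than $J/10$ of the base-$p$ digits of $n$ in places $1,\dots,J-1$ are at least $p/2$. The first event depends only on the digit in place $0$ and has probability $O_R(1/p)$. A uniform digit is at least $p/2$ with probability at least $1/3$. By Chernoff's bound the second event has probability $\ll e^{-c'J}\ll(\log p)/L$. Summing over $p\le X^\delta$ gives the result.
\end{proof}

\section{Nilsequence estimates}\label{sec:nil}

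In Sections \ref{sec:nil}--\ref{sec:dil}, and in the proof of Proposition \ref{unif}, limits are taken along a non-principal ultrafilter on a sequence $X\to\infty$. Objects may depend on $X$ unless they are called fixed. A property of a \emph{family} is required of every choice of one member for each $X$, so estimates are uniform over families.

Fix a connected, simply connected nilpotent Lie group $G$, a lattice $\Gamma$, and a rational basis of the Lie algebra adapted to the lower central series $G=C_1\supset C_2\supset\cdots$. Fix $s\ge1$. Let $\GG$ be the group of maps
\[
g(t)=\exp\Big(\sum_{i\ge0}t^iY_i\Big),\qquad \exp Y_i\in C_{\lceil i/s\rceil}\quad(i\ge1).
\]
These are the polynomial sequences for the filtration $(C_{\lceil i/s\rceil})$. Polynomial sequences of any given degree lie in $\GG$ once $s$ is large. The group $\GG$ is preserved by automorphisms of $G$ and by dilations $g\mapsto g(\lambda\,\cdot)$.

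The \emph{coefficients} of $g$ are the coordinates of the $Y_i$. We call $g$
\begin{itemize}
\item \emph{$M$-rational} if its coefficients have a common denominator at most $M$;
\item \emph{$\ell$-integral} if they are rational with denominators prime to $\ell$;
\item \emph{$M$-smooth} on an interval $J$ if $|\log g(t)|\le M$ for $t\in J$.
\end{itemize}
The values on $\ZZ$ of all $M$-rational $\gamma$ lie in one lattice $\Gamma_M$, and $\gamma(n)\Gamma$ has period $O_M(1)$. If the coefficients of $\gamma$ are multiples of a suitable fixed integer, then $\gamma(\ZZ)\subset\Gamma$.

We say that $g$ and $g'$ are \emph{$M$-related} on $J$ if
\begin{equation}\label{rel}
g=\eps\,\alpha(g')\,\gamma,
\end{equation}
where $\eps\in\GG$ is $M$-smooth on $J$, $\gamma\in\GG$ is $M$-rational, and $\alpha$ is an automorphism of $G$ whose matrix is rational of height at most $M$. We write $g\sim g'$ if this holds with $M=O(1)$. Relations may be inverted, composed, and moved to neighboring intervals of comparable length, at the cost of replacing $M$ by $O_M(1)$.

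We call $g$ \emph{$M$-reducible} on $J$ if there is a nonzero rational homomorphism $\eta:G\to\RR$ of height at most $M$ such that $\eta\circ g$ is $M$-related to $0$. It is \emph{irreducible} if this holds for no fixed $M$. Relations and reducibility pass from $(g,J)$ to $(g(d\,\cdot),J/d)$ for all integers $d\ge1$. Below, all intervals $J$ have $|J|\to\infty$.

The first lemma is the limiting form of the equidistribution and factorization theorems of Green and Tao \cite[Theorems 1.19 and 2.9, and \S9]{GT}.

\begin{lem}\label{GT}
\textup{(a)} If $g$ is irreducible on $J$, and $\Gamma'$ is a fixed lattice commensurable with $\Gamma$, then $g(n)\Gamma'$ is asymptotically equidistributed in $G/\Gamma'$ on every progression in $J$ with $\gg|J|$ terms.

\textup{(b)} Every $g\in\GG$ factors in $\GG$ as $\eps g_1\gamma$. Here $\eps$ is $O(1)$-smooth on $J$, $\gamma$ is $O(1)$-rational, and $g_1$ takes values in a fixed connected rational subgroup $H$, where it is equidistributed in the sense of \textup{(a)}. If $g$ is $M$-reducible, there is a factorization with $\eps$ being $O_M(1)$-smooth, $\gamma$ being $O_M(1)$-rational, and $g_1$ taking values in one of $O_M(1)$ proper connected rational subgroups.
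\end{lem}

Until the end of Section \ref{sec:dil} we assume that $G$ has one-dimensional center. We fix a smooth function $F$ on $G/\Gamma$, with $|F|\le1$, which transforms under the center by a nontrivial character. In particular $F$ has mean zero. Put
\[
C(g,g';J')=\sum_{n\in J'}F(g(n)\Gamma)\overline{F(g'(n)\Gamma)}.
\]
The next lemma is a variant of the large sieve in \cite{MRTTZ}.

\begin{lem}\label{corr}
Let $g'$ be irreducible on $J$, and let $J'\subset J$ be an interval.

\textup{(a)} If $g\not\sim g'$, then $C(g,g';J')=o(|J|)$.

\textup{(b)} If \eqref{rel} holds with $M=O(1)$, then $C(g,g';J')=\int_{J'}K(\eps(t))\,dt+o(|J|)$, where
\[
K(a)=\avg_n\int_{G/\Gamma'}F(a\,\alpha(z)\gamma(n)\Gamma)\overline{F(z\Gamma)}\,dz.
\]
The average is over a period of $\gamma(n)\Gamma$, and $\Gamma'\subset\Gamma$ is any lattice for which the integrand is well defined.
\end{lem}

\begin{proof}
For (b), split $J'$ into progressions on which $\gamma(n)\Gamma$ is constant and $\eps(n)$ is nearly constant, and apply Lemma \ref{GT}(a).

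For (a), factor $(g,g')=(\eps_1,\eps_2)(g_1,g_2)(\gamma_1,\gamma_2)$, with $(g_1,g_2)$ equidistributed in $H\subset G\times G$. Since $g'$ is irreducible, $H$ projects onto the second factor. Hence $N=\{z:(1,z)\in H\}$ is a connected normal subgroup of $G$. If $N$ were trivial, a comparison of dimensions would show that $g_1=\alpha(g_2)$ for a fixed rational automorphism $\alpha$, giving $g\sim g'$. So $N$ is nontrivial, and it contains the center. Split $J'$ as before. Each resulting integral over a quotient of $H$ vanishes, because $F$ has a nontrivial central character.
\end{proof}

\begin{lem}\label{rigid}
Let $g,g'\in\GG$. All but $O_M(1)$ primes $\ell\le|J|^{1/3}$ have the following property. Whenever $g=\eps\,\alpha(g')\gamma$, where $\eps$ is $M$-smooth on $J$, $\alpha$ has height at most $M$, and $\gamma(\ell\,\cdot)$ is $M$-rational, the polynomial $\gamma$ is $\ell$-integral, and hence $M$-rational.
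\end{lem}

\begin{proof}
Suppose that too many primes fail. Then two of them, $\ell$ and $\ell'$, have offending identities with the same $\alpha$, and with $\eps_{\ell'}^{-1}\eps_\ell$ as close to $1$ on $J$ as we please in terms of $M$. For each multiple $n\in J$ of $\ell\ell'$, the element $\eps_{\ell'}^{-1}\eps_\ell(n)$ fixes the point $\alpha(g'(n))\Gamma_M$. Since $G/\Gamma_M$ is compact, an element close enough to $1$ that has a fixed point is trivial. The number of such $n$ exceeds the degree, so $\eps_\ell=\eps_{\ell'}$ identically. Therefore $\gamma_\ell=\gamma_{\ell'}$. We may assume $\ell>M$, and then $\gamma_{\ell'}$ is $\ell$-integral, a contradiction.
\end{proof}

\begin{lem}\label{multiples}
\textup{(a)} If $g$ is irreducible on $J$, then $g(\ell\,\cdot)$ is irreducible on $J/\ell$ for all primes $\ell\le|J|^{1/3}$ with at most $\log L$ exceptions.

\textup{(b)} Suppose that the least prime factor of $d$ tends to infinity and that $g'(d\,\cdot)$ is irreducible on $J/d$. Suppose also that either $g\sim g'$ on $J$, or $g(d\,\cdot)\not\sim g'(d\,\cdot)$ on $J/d$. Then for all $m\mid d$ and all intervals $J'\subset J$,
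\[
m\,C(g(m\,\cdot),g'(m\,\cdot);J'/m)=C(g,g';J')+o(|J|).
\]
\end{lem}

\begin{proof}
For fixed $M$, Lemma \ref{rigid} applied to $\eta\circ g$ and $0$ shows that $g(\ell\,\cdot)$ is $M$-reducible for only $O_M(1)$ primes. Letting $M$ grow slowly gives (a). In (b), each $g'(m\,\cdot)$ is irreducible, so Lemma \ref{corr} applies. In the second case both sides are $o(|J|)$. In the first case the main terms agree, since $m$ is coprime to the period of $\gamma(n)\Gamma$.
\end{proof}

Once finitely many irreducible families have been specified, we say that $M\to\infty$ \emph{slowly} if two conditions hold. Each quantity $O_M(1)$ that we meet is at most $\log L$, and Lemmas \ref{corr}(b) and \ref{multiples}(b) remain valid for these families with $O_M(1)$-relations. Such an $M$ exists by diagonalization.

\section{Lengthening the intervals}\label{sec:long}

For $x\in\ZZ$ let $I_x=(e^{x/X},e^{(x+1)/X}]$. The interval containing $n$ has length about $n/X$, and any dilate of one $I_x$ meets at most two of these intervals. A \emph{local nilsequence} is a function, supported in $(XL^c,XL^C]$ for some fixed $0<c<C$, of the form
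\begin{equation}\label{local}
\phi(n)=c_x\one_{I'_x}(n)F(g_x(n)\Gamma)\qquad(n\in I_x).
\end{equation}
Here $|c_x|\le1$, $I'_x\subset I_x$ is an interval, and the $g_x\in\GG$ with $c_x\ne0$ form a family irreducible on the respective $I_x$. We use the inner product
\[
\langle f,f'\rangle=\lim\frac1{\log L}\sum_n\frac{f(n)\overline{f'(n)}}{n}.
\]
Functions of finite norm, modulo those of norm zero, form a Hilbert space. Let $\cS_0$ be the subspace of sums $\sum_i\lambda_i\phi_i$, where the $\phi_i$ form a family of local nilsequences and $\sum|\lambda_i|=O(1)$. The number of terms may grow with $X$. Let $\Pi$ be the orthogonal projection onto the closure of $\cS_0$.

Let $\cP$ be a set of primes in $(L^c,P]$, where $c>0$ is fixed and $P\le L^{O(1)}$. Assume that $\Lambda=\sum_{p\in\cP}1/p\gg1/\log L$, and put $w_p=1/(p\Lambda)$. Then any $(\log L)^{O(1)}$ primes have total weight $o(1)$. Define the mutually adjoint operations
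\[
Df(n)=\sum_{p\in\cP}w_pf(pn),\qquad Uf(n)=\frac1\Lambda\sum_{p\in\cP,\ p\mid n}f(n/p).
\]

\begin{lem}\label{lift}
Let $\phi\in\cS_0$ be supported on $n>XP^{10}$.

\textup{(a)} We have $D\phi\in\cS_0$ and $\|D\phi\|\le\|\phi\|$.

\textup{(b)} There is $\phi^+\in\cS_0$, supported on $n>XP^{10}$, such that
\[
\|\phi^+\|^2=\langle\phi,D\phi^+\rangle=\|D\phi\|^2.
\]
\end{lem}

\begin{proof}
(a) By Lemma \ref{multiples}(a), the polynomials $g_x(p\,\cdot)$ are irreducible, apart from terms of negligible weight. Hence $D\phi\in\cS_0$. Let $M\to\infty$ slowly. By Lemma \ref{rigid}, any two polynomials occurring in $\phi$ on the same $I_x$ satisfy the alternative in Lemma \ref{multiples}(b), with $d=p$, for all but $O_M(1)$ primes $p$. So the $w_p$-average of $\|\phi(p\,\cdot)\|^2$ is $\|\phi\|^2$, and convexity gives the bound. Here and below, averages over primes are taken before the limit.

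(b) On each $I_z$, the function $\phi(n/p)$, defined for $p\mid n$, is a linear combination of terms $\one_{I'}(n)F(g_\nu(n)\Gamma)$. Here $g_\nu=g(\cdot/p)$ for a polynomial $g$ occurring in $\phi$. Give the index $\nu$ the weight $w_p$ times the modulus of its coefficient. For each $z$ the total weight is $O(1)$. If $\sigma\in\GG$ has integer coefficients and $\sigma(\ZZ)\subset\Gamma$, we may replace $g_\nu$ by $g_\nu\sigma(\cdot/p)$ without changing the term on multiples of $p$. We shall make such a replacement for each $\nu$.

Call two indices $\nu,\nu'$, with distinct primes $p,q$, \emph{neighbors} if $g_\nu(pq\,\cdot)$ and $g_{\nu'}(pq\,\cdot)$ are $M$-related in one order or the other. For each such pair choose an identity
\[
g_\nu=\eps\,\alpha(g_{\nu'})\gamma_{\nu\nu'},
\]
with $\eps$ smooth on $I_z$ and $\gamma_{\nu\nu'}(pq\,\cdot)$ rational, all with parameter $O_M(1)$. For the reversed pair use the inverse identity. Say that two neighbors $\nu',\nu''$ of $\nu$ \emph{agree} if $\gamma_{\nu\nu'}\gamma_{\nu\nu''}^{-1}$ is $p$-integral. This is an equivalence relation on the neighbors of $\nu$.

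Given $\nu',\nu''$ with primes $q',q''$, eliminate $g_\nu$ from the two identities and apply Lemma \ref{rigid} to $g_{\nu'}(q'q''\,\cdot)$ and $g_{\nu''}(q'q''\,\cdot)$. This shows that disagreement is possible for only $O_M(1)$ primes $p$. So disagreeing triples have total weight $o(1)$. For each $\nu$ select the heaviest class of neighbors. If the remaining neighbors have weight $\beta_\nu$, then the disagreeing pairs at $\nu$ have weight at least $\beta_\nu^2$. Thus $\beta_\nu=o(1)$ on average.

Take $\nu'$ in the selected class. Choose $\sigma$ as above, congruent to $\gamma_{\nu\nu'}(p\,\cdot)^{-1}$ modulo a high fixed power of $p$. Then $\gamma_{\nu\nu'}\sigma(\cdot/p)$ is $p$-integral, and the same follows for every member of the class. Make these replacements for all $\nu$. Outside a set of pairs of weight $o(1)$, the new $\gamma_{\nu\nu'}$ is both $p$-integral and $q$-integral, and so it is $O_M(1)$-rational. For pairs that are not neighbors we still have $g_\nu(pq\,\cdot)\not\sim g_{\nu'}(pq\,\cdot)$. Together with Lemma \ref{multiples}(a), this shows that Lemma \ref{multiples}(b) applies, with $d=pq$, to almost all pairs.

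Let $\phi_p^+$ be given by the new terms, now evaluated at all integers. Then $\phi_p^+(pn)=\phi(n)$, and $\phi^+=\sum_pw_p\phi_p^+$ lies in $\cS_0$. We have shown that the $w_pw_q$-average of $\langle\phi_p^+(m\,\cdot),\phi_q^+(m\,\cdot)\rangle$ is the same for $m=1$, $m=p$ and $m=pq$. These averages are the three quantities in (b).
\end{proof}

\begin{prop}\label{amplify}
Let $b$ be supported on $n>XP^{10}$, and suppose that $b$, $Ub$ and $U^2b$ have finite norm. If $\Pi Ub\ne0$, then $\Pi U^2b\ne0$.
\end{prop}

\begin{proof}
Suppose that $\Pi U^2b=0$, and let $\psi=\Pi Ub$. Truncation to $n>XP^{10}$ preserves $\cS_0$ and so commutes with $\Pi$. Given $\kappa>0$, we may therefore choose $\phi$ as in Lemma \ref{lift} with $\|\phi-\psi\|\le\kappa$. Since $D\phi^+\in\cS_0$,
\[
\langle\psi,D\phi^+\rangle=\langle Ub,D\phi^+\rangle=\langle U^2b,\phi^+\rangle=0.
\]
Hence $\|D\phi\|^2=\langle\phi-\psi,D\phi^+\rangle\le\kappa\|\phi^+\|=\kappa\|D\phi\|$, so that $\|D\phi\|\le\kappa$. It follows that
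\[
\|\psi\|^2=\langle Ub,\psi\rangle\le|\langle b,D\phi\rangle|+\kappa\|Ub\|\le\kappa(\|b\|+\|Ub\|).
\]
As $\kappa$ is arbitrary, $\psi=0$.
\end{proof}

\section{Dilation by larger primes}\label{sec:dil}

Fix $r\ge1$ and let $L^{100}\le Q\le L^{O(1)}$. Let $D_Q$ and $w_q$ be the operation and the weights attached to the primes $q\equiv1\pmod r$ in $(Q,2Q]$. For a character $\chi$ modulo $d$, Theorem Z and Perron's formula give
\[
\sum_{p\le x}\chi(p)p^{i\tau}\log p=\one_{\chi\text{ principal}}\frac{x^{1+i\tau}}{1+i\tau}+O\big(x^{7/8}\log^2(xd(2+|\tau|))\big).
\]
Consequently, if $\chi$ is primitive of conductor $d$, and $d,|\tau|\le\exp(L^3)$, then
\begin{equation}\label{qrh}
\sum_qw_q\chi(q)q^{i\tau}=\one_{d\mid r}\int m(t)e^{i\tau t}\,dt+O(Q^{-1/20}).
\end{equation}
Here $m$ is the probability density proportional to $1/t$ on $(\log Q,\log2Q]$. It is bounded, and the integral is $O(1/(1+|\tau|))$.

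\begin{prop}\label{kill}
If $\phi$ is a local nilsequence supported on $n>X(2Q)^{10}$, then $\|D_Q\phi\|=0$.
\end{prop}

The proof occupies the next five subsections. We suppose that $\|D_Q\phi\|\ne0$.

\subsection{A graph}
By Lemma \ref{lift}(a), there is a local nilsequence $\psi$ with $\langle D_Q\phi,\psi\rangle\ne0$. We use the letter $x$ for the intervals of $\phi$ and $y$ for those of $\psi$, regard the two index sets as disjoint, and denote the polynomials by $g_x$ and $g_y$. Indices with coefficient zero are discarded. After right multiplication by polynomials that map $\ZZ$ into $\Gamma$, we may assume that all $g_x$ and $g_y$ have coefficients $O(1)$.

For sets $A,A'$ of indices of the two kinds, put $\mu(A)=|A|/X$ and
\[
\Sigma(A,A')=\sum_qw_q\sum_{x\in A}\sum_{y\in A'}\ \sum_{n\in I_y,\ qn\in I_x}\frac{\phi(qn)\overline{\psi(n)}}n.
\]
By pigeonholing the size of $n$, and rotating $\psi$, we find sets $V,V'$ of measure $O(1)$ with $\Re\Sigma(V,V')\gg1$.

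Let $M\to\infty$ slowly. An \emph{edge} is a triple $(x,y,q)$, with $x\in V$ and $y\in V'$, such that $I_x$ meets $qI_y$ and $g_x(q\,\cdot)$ is $M$-related to $g_y$ on $I_y$. For each edge we choose one such relation
\begin{equation}\label{edge}
g_x(qt)=\eps(t)\,\alpha(g_y(t))\,\gamma(t).
\end{equation}
A vertex lies on at most two edges with a given prime. The \emph{degree} of a vertex is the sum of $w_q$ over its edges. The \emph{weight} of a walk is the product of its $w_q$, and its \emph{mass} is its weight divided by $X$. Let $E(A,A')$ be the mass of the edges between $A$ and $A'$. Then
\begin{equation}\label{mix}
|\Sigma(A,A')|\le E(A,A')+o(1),\qquad E(A,A')\ll\mu(A)\mu(A')+Q^{-1/20}.
\end{equation}
The first bound follows from Lemma \ref{corr}(a). For the second, let $a$ and $a'$ be the indicator functions of the $2/X$-neighborhoods of $\bigcup_A\log I_x$ and $\bigcup_{A'}\log I_y$. Then $E(A,A')\ll\sum_qw_q\int a(t+\log q)a'(t)\,dt$. Now use Plancherel's theorem and \eqref{qrh} with $d=1$. Frequencies above $\exp(L^3)$ are negligible, since $a$ has variation $O(X)$.

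\subsection{A well-connected subgraph}
Removing vertices from $V'$, we may assume that every $y\in V'$ has degree at least a fixed $\delta>0$. Let $\Delta$ be the supremum of $\lim\Re\Sigma(A,A')/(\mu(A)\mu(A'))$ over all $A\subset V$ and $A'\subset V'$ of measure $\gg1$. By \eqref{mix}, $0<\Delta<\infty$. Fix $\kappa>0$, small in terms of $\delta$ and $\Delta$, and choose $A,A'$ for which this ratio exceeds $(1-\kappa^2/2)\Delta$.

The complement of a rectangle $B\times B'$ in $A\times A'$ is a union of two rectangles. The definition of $\Delta$ therefore gives
\begin{equation}\label{regular}
E(B,B')\ge\tfrac13\kappa^2\Delta\,\mu(A)\mu(A')\quad\text{if }\mu(B)\ge\kappa\mu(A)\text{ and }\mu(B')\ge\kappa\mu(A').
\end{equation}
In the graph induced on $A\cup A'$, repeatedly remove any $x$ of degree below $\Delta\mu(A')/10$ and any $y$ of degree below $\Delta\mu(A)/10$. The remaining sets $A_1,A_1'$ satisfy $\Re\Sigma(A_1,A_1')\ge\frac12\Delta\mu(A)\mu(A')$. In particular $\mu(A_1')\gg\Delta\mu(A')$, by \eqref{mix}.

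Let $W_\ell$ be the set of $y\in A_1'$ that lie on an edge with prime $\ell$ in the whole graph. Since $\sum_\ell w_\ell\mu(W_\ell)\ge\delta\mu(A_1')/2$, we have $\mu(W_\ell)\ge\kappa\mu(A')$ for a set of primes $\ell$ of total weight at least $\delta/4$. For these primes we claim:
\begin{itemize}
\item[$(*)$] Every vertex of $A_1\cup A_1'$, outside a set of measure $O(Q^{-1/20})$, is joined to $W_\ell$ by walks of length $2$ or $3$ of total weight $\gg1$.
\end{itemize}
By \eqref{regular}, all $x\in A_1$ outside a set $B$ with $\mu(B)<\kappa\mu(A)$ have degree $\gg1$ into $W_\ell$. Let $B'$ be the set of $y\in A_1'$ with degree at least $\Delta\mu(A)/20$ into $B$. By \eqref{mix},
\[
\Delta\mu(A)\mu(B')\ll E(B,B')\ll\kappa\mu(A)\mu(B')+Q^{-1/20},
\]
so $\mu(B')\ll Q^{-1/20}$. Every $y\in A_1'\setminus B'$ has the required walks of length $2$. Since $E(A_1,B')\le2\mu(B')$, all $x\in A_1$ outside a set of measure $O(Q^{-1/20})$ have degree $\gg1$ into $A_1'\setminus B'$. This proves $(*)$.

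\subsection{Invariant points modulo primes}
By composing the relations \eqref{edge} and their inverses, a walk from $v$ to $v'$ gives an identity
\[
g_v(\lambda t)=\eps(t)\,\alpha(g_{v'}(t))\,\gamma(t).
\]
Here $\lambda$ is the alternating product of the primes on the walk, and $\gamma$ is rational. To the walk we attach the map
\begin{equation}\label{transport}
T(\sigma)=\alpha^{-1}\big(\gamma\cdot\sigma(\lambda\,\cdot)\big)\qquad(\sigma\in\GG).
\end{equation}
It is characterized by $(g_v\sigma)(\lambda\,\cdot)=\eps\,\alpha(g_{v'}T(\sigma))$, so these maps compose along walks.

For a field $\mathbb K$ equal to $\QQ$ or $\FF_\ell$, let $\Omega(\mathbb K)=\GG(\mathbb K)/G(\mathbb K)$. This is the space of polynomials with coefficients in $\mathbb K$, modulo constants on the right, the group law being given by the Baker--Campbell--Hausdorff formula. We identify it with $\{\sigma:\sigma(0)=1\}$. The map $T$ permutes $\Omega(\QQ)$. It also permutes $\Omega(\FF_\ell)$ if $\ell>Q$ does not occur on the walk. On the other hand, the map attached to an edge $(x,y,\ell)$ is \emph{constant} modulo $\ell$, because $\sigma(\ell t)\equiv\sigma(0)$. For each $y\in W_\ell$ choose such an edge, and call this constant value $d_\ell(y)\in\Omega(\FF_\ell)$.

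Call a walk of length $6$ from $y\in W_\ell$ to $y'\in W_\ell$ \emph{bad} for $\ell$ if it uses the prime $\ell$, or if its map does not send $d_\ell(y)$ to $d_\ell(y')$. Walks of the first kind have mass $O(w_\ell)$.

Consider a walk with primes $q_1,\dots,q_6\ne\ell$, and put $q^*=q_1\cdots q_6$. Extend it by the chosen edges $(x,y,\ell)$ and $(x',y',\ell)$ to a walk from $x$ to $x'$. In the resulting identity, $\lambda$ depends only on the $q_i$, the factor $\eps$ is $O_M(1)$-smooth on $I_{x'}$, and $\gamma(q^*\ell\,\cdot)$ is $O_M(1)$-rational. Suppose that $\gamma$ is $\ell$-integral. Then the extended walk sends $1$ to an $\ell$-integral polynomial. Follow this by the edge from $x'$ to $y'$ and reduce modulo $\ell$. We find that the original walk sends $d_\ell(y)$ to $d_\ell(y')$.

Now apply Lemma \ref{rigid} to $g_x(\lambda q^*\,\cdot)$ and $g_{x'}(q^*\,\cdot)$ on $I_{x'}/q^*$. Given $x,x',q_1,\dots,q_6$, it shows that there are bad walks of the second kind for only $O_M(1)$ primes $\ell$, and for each of these there are $O(1)$ walks. Moreover $x$ and the $q_i$ determine $x'$ up to $O(1)$ choices. So the mass of such walks, summed over all $\ell$, is $O_M(1)$. We may therefore choose a set $\mathcal L$ of $\lceil L^3\rceil$ primes which satisfy $(*)$ and whose bad walks have mass $O(Q^{-1/2})$.

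Let $\ell\in\mathcal L$. For each vertex $v$ covered by $(*)$, choose one of its walks to $W_\ell$ at random, independently and with probability proportional to weight. Let $s_\ell(v)\in\Omega(\FF_\ell)$ be the point obtained by carrying $d_\ell$ back along this walk. If the walk uses $\ell$, or if $v$ is not covered, define $s_\ell(v)$ arbitrarily. Say that an edge $(x,y,q)$ \emph{respects} $s_\ell$ if $q\ne\ell$ and its map sends $s_\ell(x)$ to $s_\ell(y)$. If an edge between covered vertices fails to do so, then together with the two chosen walks it forms a bad walk. Taking expectations, we find a choice for which the edges between $A_1$ and $A_1'$ that do not respect $s_\ell$ have mass $O(Q^{-1/20})$.

Delete these edges for every $\ell\in\mathcal L$. Their total mass is $O(L^3Q^{-1/20})=o(1)$. Then repeatedly remove vertices whose remaining edges carry fewer than $Q^{1/2}$ distinct primes. This again costs mass $o(1)$. We are left with a graph $\mathcal G$ on sets $A_2,A_2'$ such that
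\begin{equation}\label{survive}
|\Sigma(A_2,A_2')|\gg1.
\end{equation}
The edges between $A_2$ and $A_2'$ that are missing from $\mathcal G$ have mass $o(1)$, and every edge of $\mathcal G$ respects every $s_\ell$ with $\ell\in\mathcal L$.

\subsection{Rational invariant points}
We claim that there are $\sigma_v\in\Omega(\QQ)$, with coefficients of height $\exp(O(L\log L))$, such that each edge $(x,y,q)$ of $\mathcal G$ sends $\sigma_x$ to $\sigma_y$.

Let $h=\lceil L\rceil$. Walks in $\mathcal G$ from $v$ with $h$ distinct primes realize at least $(Q^{1/2}-h)^h/h!$ different sets of primes. This exceeds the number $O(X)$ of vertices, so two walks with different sets end at the same place. We obtain a closed walk at $v$ of length $2h$. Reversing it if necessary, we may assume that its multiplier $\lambda$ has $q$-adic valuation $1$ for some $q>Q$.

The polynomial $\gamma$ in \eqref{edge} has coefficients of size $X^{O(1)}$, because the other three polynomials there do. It follows that $\lambda,\alpha,\gamma$ for the closed walk have height $\exp(O(L\log L))$. Now solve the equation $T(\sigma)=\sigma$ in $\Omega$, one quotient $C_j/C_{j+1}$ at a time. Once the earlier quotients are known, the coefficient of $t^i$, for $i\ge1$, satisfies a linear system with matrix $\lambda^i\alpha_j^{-1}-1$, where $\alpha_j$ is the action of $\alpha$ on $C_j/C_{j+1}$. This matrix is congruent to $-1$ modulo $q$, so it is invertible.

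Thus $T$ has a unique fixed point $\sigma_v\in\Omega(\QQ)$, and it has the stated height. For all but $O(L^2)$ primes $\ell$, the reduction of $\sigma_v$ is also the unique fixed point in $\Omega(\FF_\ell)$. But $s_\ell(v)$ is a fixed point. Hence $\sigma_v\equiv s_\ell(v)\pmod\ell$ for all but $O(L^2)$ primes $\ell\in\mathcal L$.

For an edge of $\mathcal G$, it follows that $T(\sigma_x)$ and $\sigma_y$ are congruent modulo at least $L^3/2$ primes. Their heights are $\exp(O(L\log L))$, so they are equal. This proves the claim. In the notation of \eqref{edge}, it says that
\begin{equation}\label{cobound}
\gamma(t)\,\sigma_x(qt)=\alpha(\sigma_y(t))\,c
\end{equation}
for some constant $c\in G$ depending on the edge.

\subsection{Passing to characters}
Put $g_v(t,\xi)=g_v(t)\sigma_v(t)\sigma_v(\xi)^{-1}$. The point $g_v(t,\xi)\Gamma$ is periodic in $\xi\in\ZZ$, with a period $r_v\le\exp(L^2)$. It is therefore defined for $\xi$ in the profinite integers $\Zh$. By \eqref{edge} and \eqref{cobound}, every edge of $\mathcal G$ satisfies
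\begin{equation}\label{twovar}
g_x(qt,q\xi)=\eps(t)\,\alpha(g_y(t,\xi))\,\gamma(\xi).
\end{equation}
Define $\Phi(t,\xi)=c_x\one_{I_x'}(t)F(g_x(t,\xi)\Gamma)$ for $t\in I_x$ with $x\in A_2$, and $\Phi=0$ elsewhere. Define $\Psi$ from $\psi$ and $A_2'$ in the same way. We claim that
\begin{equation}\label{adelic}
\sum_qw_q\int_0^\infty\!\!\int_{\Zh}\Phi(qt,q\xi)\overline{\Psi(t,\xi)}\,d\xi\,\frac{dt}t=\Sigma(A_2,A_2')+o(1).
\end{equation}

To see this, approximate the integrals by sums over the points $(n/N,n)$. Here $N$ is very large in terms of $X$, and is congruent to $1$ modulo a high power of all denominators of the $\sigma_v$. Set $g_v^N(t)=g_v(t/N,t)$. Then $g_v^N(N\,\cdot)$ is $g_v$ times a polynomial with integer coefficients. Since relations and reducibility pass to multiples of $N$, the polynomial $g_v^N$ is irreducible on $NI_v$. For the same reason $g_x^N(q\,\cdot)\not\sim g_y^N$ if $(x,y,q)$ is not an edge. By Lemma \ref{corr}(a), such triples contribute $o(1)$ to both sides of \eqref{adelic}. For edges of $\mathcal G$, Lemma \ref{corr}(b) applied to \eqref{edge} and \eqref{twovar} gives the same main term on both sides. The other edges have mass $o(1)$. This proves \eqref{adelic}.

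The group $\RR_+\times\Zh^\times$ acts unitarily on $L^2(\RR_+\times\Zh)$. Its characters are the pairs $(\tau,\chi)$ with $\chi$ a primitive Dirichlet character. Replace $q\in\Zh$ by the unit obtained by changing its $q$-adic component to $1$. This changes \eqref{adelic} by $o(1)$, since each $r_x$ has only $O(L^2)$ prime factors. For a similar reason it does not affect \eqref{qrh}.

Every $\chi$ in the spectrum of $\Phi$ has conductor dividing some $r_x$. The range $|\tau|>\exp(L^3)$ is negligible, because $\Phi$ has variation $O(\exp(L^2))$ in $t$. So \eqref{qrh}, \eqref{survive} and \eqref{adelic} show that $\Phi$ has spectral mass $\gg1$ on the characters with conductor dividing $r$ and $|\tau|=O(1)$.

Average $\Phi$ over the units congruent to $1$ modulo $r$. Then convolve in $\log t$ with a fixed narrow smooth probability kernel having nonnegative Fourier transform. The result has inner product $\gg1$ with $\Phi$, and it is nearly constant in $t$ on each $I_x$. Hence there are an index $x$, and a periodic function $b$ with $|b|\le1$ that is invariant under those units, such that
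\begin{equation}\label{last}
\Big|\avg_{t\in I_x}\int_{\Zh}\Phi(t,\xi)\overline{b(\xi)}\,d\xi\Big|\gg1.
\end{equation}

Let $w>r$ be large and fixed, and let $b_1$ be the average of $b$ over the $\ell$-adic components of $\xi$ with $\ell>w$. Outside a set of measure $O(2^{-w})$, the function $b_1$ depends only on $\xi$ modulo $r\prod_{\ell\le w}\ell^w$. Since $F$ has mean zero, Lemma \ref{GT}(a) for $g_x^N$ shows that $b_1$ contributes $O(2^{-w})+o(1)$ to \eqref{last}.

For $\ell>w$, the function $b$ depends on the $\ell$-adic component only through its valuation. The vertices of a random $k$-dimensional parallelepiped in $\ZZ_\ell$ are pairwise independent. So the joint law of their valuations is within $O_k(\ell^{-2})$ of the product law in total variation. Summing over $\ell>w$ gives
\[
\|b-b_1\|_{U^k(\Zh)}^{2^k}\ll_k1/w.
\]
A bounded function that correlates with a nilsequence of bounded complexity has $U^k$ norm $\gg1$ once $k$ exceeds the degree \cite[Appendix G]{GTZ4}. Apply this on $NI_x'$, with $N$ sufficiently large. It shows that the contribution of $b-b_1$ to \eqref{last} tends to zero as $w\to\infty$. This contradicts \eqref{last}, and Proposition \ref{kill} is proved. \qed

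\subsection{Functions unchanged by small primes}

\begin{prop}\label{stable}
Let $|f|\le1$. Suppose that for every fixed $C$ we have $f(pn)=f(n)$ for all $n$ and all primes $p\equiv1\pmod r$ with $p\le L^C$. Fix $a>0$ and let $\cW=(XL^a,XL^{2a}]$. Then $\Pi(f\one_\cW)=0$.
\end{prop}

\begin{proof}
Suppose not, and fix a small $\beta>0$. Let $\cP$ and $\cQ$ be the sets of primes congruent to $1$ modulo $r$ in $(L^{\beta^2},L^\beta]$ and $(L^{100},Q_1]$ respectively. Here $Q_1\asymp L^{1/\beta}$ is chosen so that the second range is a union of dyadic intervals. Let $U$ be attached to $\cP$, and put
\[
b(n)=f(n)\one_\cW(n)\,\frac{\#\{q\in\cQ:q\mid n\}}{\sum_{q\in\cQ}1/q}.
\]
The reciprocal sums of $\cP$ and $\cQ$ are both $\asymp_r\log(1/\beta)$. By the invariance of $f$ and the Tur\'an--Kubilius computation, $\|Ub-f\one_\cW\|\to0$ as $\beta\to0$. Hence $\Pi Ub\ne0$ if $\beta$ is small. Each $U^kb$ has finite norm, since the number of prime factors of $n$ from $\cP\cup\cQ$ has bounded moments. Proposition \ref{amplify} now gives $\Pi U^kb\ne0$ for every fixed $k\ge1$.

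Take $k>11/\beta^3$, so that $U^kb$ is supported on $n>XQ_1^{10}$. There is then a local nilsequence $\phi$, supported in that range, with $\langle U^kb,\phi\rangle\ne0$. Split $\cQ$ into dyadic intervals $(Q,2Q]$, and put $b_Q(m)=f(m)\one_\cW(Qm)$. For $q\in(Q,2Q]$ we may replace $f(qm)\one_\cW(qm)$ by $b_Q(m)$, since they differ only on a set of $m$ with bounded reciprocal sum. As Dirichlet convolution is commutative, $\langle U^kb,\phi\rangle$ becomes an average over $Q$ of $\langle U^kb_Q,D_Q\phi\rangle$. We have $\|U^kb_Q\|=O(1)$, so this average vanishes by Proposition \ref{kill}, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{smooth}}\label{sec:thm2}

Let $S_u$ be the indicator function of the integers with $P^+(n)\le X^{1/u}$.

\begin{prop}\label{unif}
Fix $u\ge1$, $k\ge2$ and $\eta>0$, and let $f=S_u-\rho(u)$. Uniformly for $L^\eta\le H\le L$,
\[
\E\,\|f\|_{U^k(n,n+H]}=o(1).
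\]
\end{prop}

\begin{proof}
Suppose that this fails along a sequence of $X$, and put $a=\eta/3$. By pigeonholing, the logarithmic average of the norm is $\gg1$ on a range $\cW=(X_1L^a,X_1L^{2a}]$ with $X_1=X^{1+o(1)}$. We apply Sections \ref{sec:nil}--\ref{sec:dil} with $X_1$ in place of $X$.

The inverse theorem of Green, Tao and Ziegler \cite{GTZ} says that a bounded function with $U^k$ norm $\gg1$ on an interval correlates there with a nilsequence of bounded Lipschitz norm, on one of finitely many nilmanifolds. The $I_x$ that meet $\cW$ have length $o(H)$. After pigeonholing, we obtain a fixed nilmanifold $G/\Gamma$, a fixed continuous $F$, a fixed residue class $b\bmod r$, and a function $\phi$ of the form \eqref{local}, such that
\begin{equation}\label{witness}
\langle f\one_\cW\one_{b\bmod r},\phi\rangle\ne0.
\end{equation}
At this stage the $g_x$ are arbitrary polynomials of bounded degree, and nothing is assumed about the center. Among all such data, choose those with $\dim G$ minimal.

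We have $\dim G>0$, because $f$ has mean $o(1)$ on $b\bmod r$ in almost all intervals of length $L^{a/2}$. To see this, remove the factor $(b,r)$ and expand in characters. For the principal character, \cite[Theorem 1]{MR} compares the short averages of the real multiplicative function $S_u\chi$ with its long average. For the other characters $S_u\chi$ is non-pretentious, and its short averages are $o(1)$ in mean square by \cite[Theorem A.1]{MRT}.

By Fourier expansion we may take $F$ to be smooth, with a central character and $|F|\le1$. If that character were trivial on a central subgroup of positive dimension, we could pass to a quotient of $G$. So the center is one-dimensional and the character is nontrivial.

Finally, for each fixed $M$, the intervals on which $g_x$ is $M$-reducible contribute nothing to \eqref{witness}. Otherwise write $g_x=\eps g_1\gamma$ as in Lemma \ref{GT}(b), and pass to subintervals and residue classes on which $\eps$ is nearly constant and $\gamma\Gamma$ is constant. Pigeonholing then gives \eqref{witness} for a proper subgroup of $G$, contrary to minimality. Letting $M$ grow slowly, we may assume that $\phi$ is a local nilsequence. Now \eqref{witness} contradicts Proposition \ref{stable}, applied to $f\one_{b\bmod r}$.
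\end{proof}

The next lemma is the entropy decrement argument of \cite{Tao}, in the sharper form of \cite{TT1}. The Appendix contains a proof.

\begin{lem}\label{entropy}
Fix the forms $a_jn+b_j$ and $\kappa>0$. There is $\eta>0$ with the following property. If $X$ is large, and each $f_j$ is bounded by $1$ and takes at most two real values, then for some $P\in[L^\eta,L^{1/2}]$,
\[
\Big|\avg_{P<p\le2P}\E\,(p\one_{p\mid n}-1)\prod_{j=1}^kf_j(a_jn+b_jp)\Big|\le\kappa.
\]
\end{lem}

Since $\rho$ is continuous, Theorem \ref{smooth} follows from the next statement.

\begin{prop}\label{indep}
Under the hypotheses of Theorem \ref{smooth},
\[
\E\prod_{j=1}^kS_{u_j}(a_jn+b_j)=\prod_{j=1}^k\rho(u_j)+o(1).
\]
\end{prop}

\begin{proof}
The case $k=1$ is classical. By induction it suffices to show that $\E\prod_jf_j(a_jn+b_j)=o(1)$, where $f_1=S_{u_1}-\rho(u_1)$ and $f_j=S_{u_j}$ for $j\ge2$. We have $f_j(pn)=f_j(n)$ for $p\le L$. By \eqref{dilate} and Lemma \ref{entropy}, it is therefore enough to prove that
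\[
T:=\frac1P\sum_d\nu(d)\,\E\prod_{j=1}^kf_j(a_jn+b_jd)=o(1)
\]
for $L^\eta\le P\le L^{1/2}$. Here $\nu$ is $\log P$ times the indicator function of the primes in $(P,2P]$.

Replace $(n,d)$ by $(n-\sum_{j\ge2}b_jh_j,\ d+\sum_{j\ge2}a_jh_j)$, and average over $1\le h_j\le P$. For $j\ge2$ the $j$th form does not involve $h_j$. The first form is shifted by $\sum_{j\ge2}c_jh_j$, where $c_j=a_jb_1-a_1b_j\ne0$. Applying the Cauchy--Schwarz inequality in each $h_j$ gives
\[
|T|^{2^{k-1}}\ll\avg_{\mathbf h}N(\mathbf h)\sum_{0\le b<a_1}|K_b(\mathbf h)|+o(1).
\]
Here $\mathbf h=(h_j^0,h_j^1)_{j\ge2}$ and, with products over $\omega\in\{0,1\}^{k-1}$,
\[
N(\mathbf h)=\frac1P\sum_d\prod_\omega\nu\Big(d+\sum_ja_jh_j^{\omega_j}\Big),\qquad
K_b(\mathbf h)=\E\prod_\omega f_1\Big(a_1n+b+\sum_jc_jh_j^{\omega_j}\Big).
\]
The upper bound sieve gives $\avg N^2\ll1$. Put $c_1=a_1$. Shifting $n$ by $h_1\le P$ and using Cauchy--Schwarz once more, we get
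\[
\avg K_b^2\le\E\avg_{h_j^0,h_j^1\le P}\ \prod_{\omega\in\{0,1\}^k}f_1\Big(a_1n+b+\sum_{j=1}^kc_jh_j^{\omega_j}\Big)+o(1).
\]
For given $n$, the forms on the right are pairwise non-parallel in the $2k$ variables $h_j^0,h_j^1$. By the generalized von Neumann inequality \cite[Proposition 7.1]{GT2}, the inner average is controlled by a Gowers norm of $f_1$ on an interval of length $O(P)$ around $a_1n$. So Proposition \ref{unif} gives $T=o(1)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:thm1}

Replacing $R$ by a multiple, we may assume that
\[
R(n)=c\prod_{j=1}^k(a_jn+b_j)^h,
\]
where $c,h,k\ge1$ and the forms are as in Theorem \ref{smooth}. Fix $u\ge6$ and $0<\delta<1/u$, and put $W(n)=\prod_jS_u(a_jn+b_j)$. By Proposition \ref{indep}, $\E W=\rho(u)^k+o(1)$.

\subsection{Exponential sums over smooth strings}
The proof of the next lemma uses auxiliary small primes in the manner of K\'atai \cite{Kat}.

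\begin{lem}\label{expsum}
Let $m=an+b$ be one of the forms. Let $\cP$ be a set of primes in $(X^\delta,X^{1/u}]$, and let $\theta_p$ be real numbers with $X^{-2/3}\le|p\theta_p|=o(1)$ uniformly for $p\in\cP$. Then
\[
\E\,W(n)\sum_{p\in\cP,\ p\mid m}e(m\theta_p)=o(1).
\]
\end{lem}

\begin{proof}
We may assume that $m$ is the first form. The sum over $p$ has $O(1/\delta)$ terms. Fix a finite set $\cR$ of large primes $q\equiv1\pmod a$, and put $\Lambda=\sum_{q\in\cR}1/q$ and $w_q=1/(q\Lambda)$. By the Tur\'an--Kubilius inequality, we may insert the factor $\Lambda^{-1}\#\{q\in\cR:q\mid m\}$ with an error $O_\delta(\Lambda^{-1/2})+o(1)$.

The substitution $n\mapsto qn+b(q-1)/a$ parametrizes the $n$ with $q\mid m$, and it replaces $m$ by $qm$. So the average becomes
\begin{equation}\label{katai}
\E\,S_u(m)\sum_{p\in\cP,\ p\mid m}\ \sum_{q\in\cR}w_qG_q(n)e(qm\theta_p),
\end{equation}
where
\[
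G_q(n)=\prod_{j=2}^kS_u\Big(\frac{a_jqm+ab_j-a_jb}{a}\Big).
\]
The numbers $(ab_j-a_jb)/a_j$, for $j\ge2$, are distinct and nonzero. If the primes in $\cR$ are large enough, all the forms occurring in the $G_q$ are therefore pairwise non-proportional. By Proposition \ref{indep}, the $G_q$ converge jointly to independent Bernoulli variables of mean $\rho(u)^{k-1}$.

For such variables, the Salem--Zygmund inequality \cite{SZ} bounds the expectation of
\[
\sup_\theta\Big|\sum_{q\in\cR,\ Y<q\le2Y}\big(G_q-\rho(u)^{k-1}\big)\frac{e(q\theta)}q\Big|
\]
by $O(\sqrt{\log(2Y)/Y})$. This is summable over dyadic $Y$. Hence we may replace $G_q$ by its mean in \eqref{katai}, with an error $O_\delta(1/\Lambda)+o(1)$.

What remains is at most
\[
\sum_{p\in\cP}\E\,\one_{p\mid m}\Big|\sum_{q\in\cR}w_qe(qm\theta_p)\Big|.
\]
Write $m=pm'$, drop the congruence modulo $a$, and apply Cauchy--Schwarz in $m'$. For $q\ne q'$, the frequency $(q-q')p\theta_p$ is at distance at least $X^{-2/3}$ from $\ZZ$, while $m'\gg X^{5/6}$. So these terms are negligible. The terms with $q=q'$ give $O_\delta((\sum_qw_q^2)^{1/2})=O_\delta(1/\Lambda)$. Since $\Lambda$ can be taken arbitrarily large, the lemma follows.
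\end{proof}

\subsection{Counting carries}
For $X^\delta<p\le X^{1/u}$ let $J(p)=\lfloor L/(2\log p)\rfloor$, so that $u/2-1\le J(p)\le1/(2\delta)$. Call $p$ \emph{deficient} for $n$ if fewer than $h$ of the numbers $\{n/p^i\}$, $2\le i\le J(p)$, are at least $\frac12$.

Fix $J$ and one of the forms $m=an+b$. The corresponding subset of $(\RR/\ZZ)^{J-1}$ is a finite union of boxes, of measure at most $J^h2^{1-J}$. Majorize its indicator function by a fixed trigonometric polynomial with constant term at most $J^h2^{2-J}$. For $J(p)=J$, a nonconstant term of this polynomial has the value
\[
e\Big(\sum_{i=2}^J\frac{\lambda_in}{p^i}\Big)=e(m\theta_p)+o(1),\qquad\theta_p=\frac1a\sum_{i=2}^J\frac{\lambda_i}{p^i}.
\]
The first nonzero $\lambda_i$ dominates, so $X^{-1/2}\ll|p\theta_p|\ll1/p$. By Lemma \ref{expsum}, only the constant term contributes. Also $m$ has at most $2J+3$ prime factors with $J(p)=J$. Therefore
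\[
\E\,W(n)\,\#\{p\mid m:\ X^\delta<p\le X^{1/u},\ J(p)=J,\ p\text{ deficient}\}\le(2J+3)J^h2^{2-J}\rho(u)^k+o(1).
\]
Choose $u$ so large that
\[
k\sum_{J\ge u/2-1}(2J+3)J^h2^{2-J}\le\tfrac14.
\]
Then choose $\delta$ so small that the probability in Proposition \ref{small} is at most $\frac14\rho(u)^k+o(1)$.

With probability $1-o(1)$, no prime $p>X^\delta$ has $p^2\mid\prod_j(a_jn+b_j)$. Thus, with probability at least $\frac12\rho(u)^k-o(1)$, all of the following hold:
\begin{itemize}
\item $R(n)$ has no prime factor above $X^{1/u}$;
\item each prime factor $p>X^\delta$ of $R(n)$ has exponent $h$ and is not deficient, so that $p^h\mid\bn$ by Kummer's criterion;
\item $v_p(R(n))\le v_p\bn$ for every $p\le X^\delta$.
\end{itemize}
For these $n$ we have $R(n)\mid\bn$. The lower logarithmic density of such $n$ is therefore at least $\frac12\rho(u)^k$. \qed

\appendix
\section{Proof of Lemma \ref{entropy}}

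Let $Z(n)$ be the list of values $f_j(a_jn+i)$ with $1\le j\le k$ and $0\le i<a_j$. Let $P$ run over the powers of two in $[L^\eta,L^{1/2}]$. Put $Z_P=(Z(n+i))_{-KP<i\le KP}$, where $K$ is large in terms of the forms. Let $Y_P$ and $Y'_P$ be the lists of residues of $n$ modulo the primes in $(P,2P]$ and $[2,P]$ respectively. The product of these moduli is $X^{o(1)}$. So the residues are independent and uniform, and $n$ is invariant under shifts of size $O(P)$, up to errors in entropy that are a negative power of $X$. We suppress those errors.

Write $\mathbf H$ for entropy, and $\mathbf I_P$ for the mutual information of $Z_P$ and $Y_P$ given $Y_P'$. The list $Z_{2P}$ consists of two shifts of $Z_P$, so
\[
\mathbf H(Z_{2P}\mid Y'_{2P})\le2\mathbf H(Z_P\mid Y'_{2P})=2\mathbf H(Z_P\mid Y'_P)-2\mathbf I_P.
\]
Dividing by $2P$ and summing gives $\sum_P\mathbf I_P/P\ll1$. On the other hand, $\sum_P1/\log P\gg\log(1/\eta)$. Hence for some $P$ we have $\mathbf I_P\ll N/\log(1/\eta)$, where $N$ is the number of primes in $(P,2P]$. Since $Y_P$ is independent of $Y'_P$, the unconditional mutual information of $Z_P$ and $Y_P$ is at most $\mathbf I_P$.

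By shift invariance, the average in the lemma is $N^{-1}\E\sum_pF_p+o(1)$, where
\[
F_p=\frac1P\sum_{i=1}^P(p\one_{p\mid n+i}-1)\prod_jf_j(a_j(n+i)+b_jp).
\]
This is a function of $Z_P$ and $n\bmod p$, and $|F_p|\le3$. For a given value of $Z_P$ it has mean zero when the residue is uniform. The variational formula for relative entropy and Hoeffding's lemma give, for every real $\theta$,
\[
\theta\,\E\sum_pF_p\le\mathbf I_P+O(\theta^2N).
\]
Optimizing $\theta$, we find that the average is $O((\log(1/\eta))^{-1/2})$. This is at most $\kappa$ when $\eta$ is small. \qed

\begin{thebibliography}{99}

\bibitem{Bal} H. Balakran, \emph{On the values of $n$ which make $(2n)!/(n+1)!(n+1)!$ an integer}, J. Indian Math. Soc. \textbf{18} (1929), 97--100.

\bibitem{BW} A. Balog and T. D. Wooley, \emph{On strings of consecutive integers with no large prime factors}, J. Austral. Math. Soc. Ser. A \textbf{64} (1998), 266--276.

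\bibitem{Bloom} T. F. Bloom, \emph{Erd\H os problems}, \texttt{www.erdosproblems.com}.

\bibitem{EG} P. Erd\H os and R. L. Graham, \emph{Old and new problems and results in combinatorial number theory}, Monogr. Enseign. Math. \textbf{28}, Geneva, 1980.

\bibitem{EGRS} P. Erd\H os, R. L. Graham, I. Z. Ruzsa and E. G. Straus, \emph{On the prime factors of $\binom{2n}{n}$}, Math. Comp. \textbf{29} (1975), 83--92.

\bibitem{FK} K. Ford and S. Konyagin, \emph{Divisibility of the central binomial coefficient $\binom{2n}{n}$}, Trans. Amer. Math. Soc. \textbf{374} (2021), 923--953.

\bibitem{GT2} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem{GTZ4} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^4$-norm}, Glasg. Math. J. \textbf{53} (2011), 1--50.

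\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012), 1231--1372.

\bibitem{Hil} A. Hildebrand, \emph{On integer sets containing strings of consecutive integers}, Mathematika \textbf{36} (1989), 60--70.

\bibitem{Kat} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. \textbf{47} (1986), 223--225.

\bibitem{Liu} B. Liu, \emph{Improved zero-free half-planes for the quasi-Riemann hypothesis}, arXiv:2610.12234.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. \textbf{183} (2016), 1015--1056.

\bibitem{MRSTT} K. Matom\"aki, M. Radziwi\l\l, X. Shao, T. Tao and J. Ter\"av\"ainen, \emph{Higher uniformity of arithmetic functions in short intervals II. Almost all intervals}, arXiv:2411.05770.

\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory \textbf{9} (2015), 2167--2196.

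\bibitem{MRT2} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, \emph{Fourier uniformity of bounded multiplicative functions in short intervals on average}, Invent. Math. \textbf{220} (2020), 1--58.

\bibitem{MRTTZ} K. Matom\"aki, M. Radziwi\l\l, T. Tao, J. Ter\"av\"ainen and T. Ziegler, \emph{Higher uniformity of bounded multiplicative functions in short intervals on average}, Ann. of Math. \textbf{197} (2023), 739--857.

\bibitem{OAD} OpenAI, \emph{The joint Dickman law for consecutive integers}, preprint, September 24, 2026, \texttt{github.com/openai/math}.

\bibitem{QRH} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, September 30, 2026, \texttt{github.com/openai/math}.

\bibitem{QRH2} OpenAI, \emph{The quasi-Riemann hypothesis (alternate $11/12$ proof)}, preprint, October 5, 2026, \texttt{github.com/openai/math}.

\bibitem{Pil} C. Pilatte, \emph{Improved bounds for the Fourier uniformity conjecture}, arXiv:2604.26564.

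\bibitem{Pom} C. Pomerance, \emph{Divisors of the middle binomial coefficient}, Amer. Math. Monthly \textbf{122} (2015), 636--644.

\bibitem{Pom2} C. Pomerance, \emph{Remarks on the middle binomial coefficient}, Integers \textbf{26} (2026), Paper A47.

\bibitem{SZ} R. Salem and A. Zygmund, \emph{Some properties of trigonometric series whose terms have random signs}, Acta Math. \textbf{91} (1954), 245--301.

\bibitem{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem{TaoEq} T. Tao, \emph{Equivalence of the logarithmically averaged Chowla and Sarnak conjectures}, in Number theory---Diophantine problems, uniform distribution and applications, Springer, 2017, 391--421.

\bibitem{TT1} T. Tao and J. Ter\"av\"ainen, \emph{The structure of logarithmically averaged correlations of multiplicative functions, with applications to the Chowla and Elliott conjectures}, Duke Math. J. \textbf{168} (2019), 1977--2027.

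\bibitem{TT2} T. Tao and J. Ter\"av\"ainen, \emph{Value patterns of multiplicative functions and related sequences}, Forum Math. Sigma \textbf{7} (2019), e33.

\bibitem{Ter} J. Ter\"av\"ainen, \emph{On binary correlations of multiplicative functions}, Forum Math. Sigma \textbf{6} (2018), e10.

\bibitem{W1} M. N. Walsh, \emph{Phase relations and pyramids}, arXiv:2304.09792.

\bibitem{W2} M. N. Walsh, \emph{Stability under scaling in the local phases of multiplicative functions}, arXiv:2310.07873.

\end{thebibliography}
\end{document}
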